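\documentclass{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{Rmk}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}_f}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\mass}{\operatorname{mass}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[Effective genus theory in large rank]{Effective genus theory for quadratic lattices of large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Smith-Minkowski-Siegel mass formula measures the size of a genus of positive definite quadratic lattices. We determine how far apart its classes can be. For every genus of rank $n\geq100$ and level $N$, we prove that any two classes are related by a rational isometry whose denominator is prime to $2N$ and at most $(nN)^C$, with $C$ an absolute constant. The bound given by the spectral gap is exponential in $n$. More precisely, for $p\nmid 2N$, the neighbors of any lattice, of any type of $p$-power index at least $(nNp)^{Cn}$, meet every class of their spinor genus in essentially the proportion predicted by the mass formula. Both bounds are optimal in $n$ up to the value of $C$. The proof rests on a sup-norm bound for automorphic forms of small Howe rank which is uniform in $n$ and $N$. As an example, we show that for a fixed odd prime $p$, Kneser's $p$-neighbor graph on the genus of $x_1^2+\cdots+x_n^2$ has diameter of order exactly $n\log n$.
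\end{abstract}

\maketitle

\section{Introduction}

The notion of a genus has guided the classification of integral quadratic forms from Gauss, Eisenstein and Smith to Minkowski and Siegel. It has two classical descriptions: two forms of the same determinant lie in one genus if they are everywhere locally equivalent, or equivalently if one is carried to the other by a rational substitution whose denominator is prime to twice the determinant (see \cite{Si}). The first description leads to the mass formula. Its local factors are now explicit, through the work of J.~H.~Conway and N.~J.~A.~Sloane \cite{CS1}, W.~T.~Gan and J.-K.~Yu \cite{GY} and S.~Cho \cite{Cho}, and through \cite{Dy} for arbitrary dyadic fields.

The second description is the one that produces the classes. In M.~Kneser's method \cite{Kn1} one moves from a lattice to its $p$-neighbors until the mass is exhausted. Strong approximation shows that every class of a spinor genus is eventually reached \cite{BH}, but it gives no bound for the number of steps or for the denominator.

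Quantitative results have come from the spectral gap of Hecke operators. We mention the equidistribution theorem of L.~Clozel, H.~Oh and E.~Ullmo \cite{COU}, the decay estimates of Oh \cite{Oh}, and the approximation exponents of A.~Ghosh, A.~Gorodnik and A.~Nevo \cite{GGN}. G.~Chenevier \cite{Ch} determined the statistics of $p$-neighbors in a fixed genus as $p\to\infty$. These methods lose a great deal when the rank $n$ is large. On a genus of level $N$, a Hecke operator of index $D$ contracts by a power of $D$ whose exponent does not grow with $n$, while one class may carry as little as $(nN)^{-cn^2}$ of the mass. The spectral gap therefore asks for $D\geq(nN)^{Cn^2}$, and gives denominators of size $(nN)^{Cn}$. We know of no better bound in the literature that is uniform in the rank.

Our main result (Theorem \ref{main}) is that $D\geq(nNp)^{Cn}$ suffices. For \emph{every} lattice $L$ of rank $n\geq100$ and level $N$, every prime $p\nmid2N$, and every type of neighbor of $p$-power index $D\geq(nNp)^{Cn}$, a random neighbor of $L$ is isometric to a given lattice $L'$ of the appropriate spinor genus $\mathcal S$ with probability
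\[
\frac{1}{|\Or(L')|\cdot\mass(\mathcal S)}\left(1+O(D^{-1/200})\right).
\]
It follows that the denominator in the classical description of a genus can always be taken at most $(nN)^C$ (Theorem \ref{denominator}). The same theorem gives a local-global principle for representations in every codimension, including $0$, $1$ and $2$, up to a scaling of polynomial size. The mass formula shows that the dependence on $n$ is optimal apart from the value of $C$. We do not determine the best $C$, and we do not treat neighbors at primes dividing $2N$.

The strategy of playing the size of an eigenvalue against the size of its eigenspace goes back to P.~Sarnak and X.~Xue \cite{SX}. We filter the functions on a genus by the rank introduced by R.~Howe \cite{Ho} and developed for orthogonal groups by J.-S.~Li \cite{Li}. The new point is Theorem \ref{sup}: a function of rank at most $2s$ at the single prime $p$ satisfies
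\[
\|f\|_\infty\leq(nNp)^{Csn}\|f\|_2 .
\]
We prove this by restricting $f$ to an orthogonal subgroup in a constant fraction fewer variables. Restriction to subgroups is a familiar tool for bounding eigenvalues \cite{BS}; here it bounds values, and Siegel's formula controls the loss. No classification of automorphic representations is used.

The paper is arranged in the following way. Section 2 fixes notations and replaces an arbitrary lattice by a standard one with a level structure. Section 3 treats functions of small rank. In Section 4 we construct and count orthogonal frames, and in Section 5 we prove the main theorems. Section 6 works out the example $x_1^2+\cdots+x_n^2$. One group-theoretic lemma is proved in the Appendix.

\section{Standard lattices and notations}

\subsection{Notations}

We follow \cite{O} for genera, spinor genera and spinor norms. All lattices over $\Z$ are positive definite, with bilinear form $\langle-,-\rangle$ and $Q(x)=|x|^2=\langle x,x\rangle$. We write $L^\#$ for the dual lattice and $\covol(L)$ for the square root of the determinant. The lattice $L$ is \emph{integral} if $L\subset L^\#$, and its \emph{level} is then the exponent of $L^\#/L$. The letter $v$ denotes a prime, $L_v=L\otimes\Z_v$, and $\A$ is the ring of finite ad\`eles. The \emph{mass} of a set of classes is $\sum1/|\Or(L')|$, summed over these classes. The constants $C,C_0,C_1,\dots$ are positive and absolute.

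Let $L$ be integral of rank $n$ and level $N$, and let $p\nmid2N$ be a prime. Then $L_p$ is the orthogonal sum of an anisotropic lattice and $k\geq n/2-1$ hyperbolic planes $\Z_pf_i+\Z_pf_i'$. A \emph{type} is a sequence of integers $\lambda=(\lambda_1\geq\dots\geq\lambda_k\geq0)$, and $|\lambda|=\sum\lambda_i$. Let $t_\lambda$ multiply $f_i$ by $p^{-\lambda_i}$ and $f_i'$ by $p^{\lambda_i}$, and fix the anisotropic part.

\begin{Def}
A \emph{neighbor of $L$ of type $\lambda$} is a lattice $L''$ on $L\otimes\Q$ such that $L''_v=L_v$ for $v\neq p$ and $L''_p=\kappa t_\lambda L_p$ for some $\kappa\in\Or(L_p)$. Its \emph{index} is $[L:L\cap L'']=p^{|\lambda|}$.
\end{Def}

Such a neighbor satisfies $p^{\lambda_1}L\subset L''\subset p^{-\lambda_1}L$. Its spinor genus depends only on that of $L$ and on $\lambda$, and it is the spinor genus of $L$ when $|\lambda|$ is even. Kneser's $p$-neighbors are the neighbors of type $(1,0,\dots,0)$.

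\subsection{Known results}

Besides Witt's theorem and strong approximation, we use the following facts.
\begin{itemize}
\item[i)] A unimodular $\Z_v$-lattice of rank at least $5$ splits off a hyperbolic plane (\cite{O}, 92:1 and 93:18).
\item[ii)] Let $v$ be odd. Cancellation holds for $\Z_v$-lattices (\cite{O}, 92:3). If $P$ is unimodular, then $\Or(P)$ is transitive on the tuples in $P$ that are linearly independent modulo $v$ and have a given Gram matrix (\cite{Kn2}, Section 4).
\item[iii)] On a nondegenerate quadratic space over $\Q_v$, any two lattices that are maximal subject to $Q(P)\subset\Z_v$ are isometric (\cite{O}, 91:2).
\item[iv)] An indefinite diagonal form in five variables, with nonzero integer coefficients bounded by $H$, has a nontrivial integral zero of size $O(H^2)$ (Meyer's theorem and \cite{Ca}).
\item[v)] Let $P$ be a lattice of rank $d$. The product of the last successive minimum of $P$ and the first one of $P^\#$ is at most $d$. For $\sigma>0$, the vectors with $|x|\leq\sqrt d/\sigma$ contribute at least half of $\sum_{x\in P}e^{-\pi\sigma^2Q(x)}$ (\cite{Ba}, Theorem 2.1 and Lemma 1.5).
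\item[vi)] (Siegel's formula, in the form of \cite{We}.) Let $P$ be a lattice of rank $d\geq5$, let $H=\Or(P\otimes\Q)$, and let $U=\prod U_v$ with $U_v\subset P_v$ compact open and $U_v=P_v$ for almost all $v$. For an integer $q>0$, the mean over $h\in H(\Q)\backslash H(\A)$ of $\#\{x\in P\otimes\Q:Q(x)=q,\ h^{-1}x\in U\}$ is
\[
\frac{\pi^{d/2}q^{d/2-1}}{\Gamma(d/2)\covol(P)}\prod_v\alpha_v,\qquad
\alpha_v=\lim_{e\to\infty}v^e\operatorname{vol}\{x\in U_v:Q(x)\equiv q\bmod v^e\},
\]
where $\operatorname{vol}(P_v)=1$.
\end{itemize}

\begin{Lem}\label{comm}
Let $P$ and $P'$ be integral lattices on the same quadratic space over $\Q_v$, with $lP^\#\subset P$ and $l'P'^\#\subset P'$. There is an isometry $h$ such that $2l\,hP'\subset P$ and $2l'P\subset hP'$.
\end{Lem}

\begin{proof}
A maximal lattice $\widetilde P\supset P$ as in iii) lies in $\frac12P^\#$, so $2l\widetilde P\subset P$. Choose $\widetilde P'\supset P'$ likewise, and take $h$ with $h\widetilde P'=\widetilde P$.
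\end{proof}

\subsection{Standard lattices}

Fix an integral ternary lattice $\Lambda_3$ of squarefree level, a positive integer $M$ divisible by $4$ and by this level, and a prime $p\nmid M$. Note that $\det\Lambda_3\leq M^3$. For $n\geq3$ put
\[
\Lambda_n=\Z^{n-3}\perp\Lambda_3,\qquad V_n=\Lambda_n\otimes\Q,\qquad G_n=\Or(V_n).
\]
Let $e_1,\dots,e_{n-3}$ be the standard basis of $\Z^{n-3}$. We identify $\Lambda_{n-j}$ with the orthogonal complement of $e_1,\dots,e_j$, and $G_{n-j}$ with the stabilizer of these vectors. We drop the index $n$ when it is fixed.

The compact space $[G]=G(\Q)\backslash G(\A)$ carries its invariant probability measure, and $G(\A)$ acts on $\cH=L^2([G])$ by $(\pi(g)f)(x)=f(xg)$. For an integer $m\geq1$ put
\[
K(m)=\prod_v\{\kappa\in\Or(\Lambda_v):(\kappa-1)\Lambda_v\subset m\Lambda_v\},\qquad K_p=\Or(\Lambda_p).
\]
A function on $[G]$ has \emph{level $m$} if it is right $K(m)$-invariant.

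\begin{Lem}\label{standard}
Let $L$ be integral of rank $n\geq4$ and level $N$, and put $M=8N^2$. We can choose $\Lambda_3$, an identification $L\otimes\Q=V_n$, and $g_0\in G(\A)$ such that $g_0\Lambda_v=L_v$ for $v\nmid2N$ and $g_0K(M)g_0^{-1}$ stabilizes $L$.
\end{Lem}

\begin{proof}
A positive definite rational space of dimension at least $4$ represents $1$, so $L\otimes\Q=\Q^{n-3}\perp V_3$. Let $\Lambda_3$ be maximal among the integral lattices on $V_3$. If $x\in\Lambda_3^\#$ had order $v^e$ modulo $\Lambda_3$ with $e\geq2$, we could adjoin $v^{e-1}x$. Thus the level of $\Lambda_3$ is squarefree. For $v\nmid2N$, the lattice $L_v$ splits off $\Z_v^{n-3}$ with unimodular complement. By iii), $\Lambda_{3,v}$ is then unimodular and $\Lambda_v\cong L_v$. Hence the level of $\Lambda_3$ divides $2N$.

For $v\mid2N$, Lemma \ref{comm} gives $g_{0,v}$ with $2Ng_0\Lambda_v\subset L_v$ and $4NL_v\subset g_0\Lambda_v$. For $\kappa\in K(M)$ we get $(g_0\kappa g_0^{-1}-1)L_v\subset2Ng_0\Lambda_v\subset L_v$.
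\end{proof}

\begin{Lem}\label{trivial}
A function $f$ of level $Mp^j$ on $[G_n]$ satisfies $\|f\|_\infty^2\leq(nM)^{4n^2}p^{jn^2}\|f\|_2^2$.
\end{Lem}

\begin{proof}
Let $L$ be in the genus of $\Lambda$. Nonzero vectors of $L^\#$ have $Q\geq1/M$, so by v) the successive minima of $L$ are at most $n\sqrt M$. Hence $L$ has a basis of vectors of length at most $n^2\sqrt M$, and the genus has at most $(3n^4M)^{n^2}$ classes. Moreover $|\Or(L)|\leq3^{n^2}$, because $\Or(L)$ acts faithfully on $L/3L$. Every $K(1)$-orbit in $[G]$ therefore has measure at least $(9n^4M)^{-n^2}$. The subgroup $K(Mp^j)$ is normal in $K(1)$ of index at most $(Mp^j)^{n^2}$, so each of its orbits has measure at least $(9n^4M^2p^j)^{-n^2}$.
\end{proof}

\section{Functions of small rank}

\subsection{The rank filtration}

The definition below and Lemma \ref{pure} are adapted from \cite{Ho} and \cite{Li}. For a totally isotropic subspace $E\subset V_p$, let $\mathcal N(E)\cong\wedge^2E$ be the abelian group generated by the isometries
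\[
z\longmapsto z+\langle z,y\rangle x-\langle z,x\rangle y\qquad(x,y\in E).
\]
A character of $\Q_p$ with kernel $\Z_p$ identifies the dual of $\mathcal N(E)$ with the space of alternating forms on $E$. The action of $\mathcal N(E)$ on $\cH$ thus gives a projection-valued measure $P_E$ on this space. Let $\cH_s(E)$ be the image of the projection attached to the forms of rank at most $2s$.

\begin{Def}
For $s\geq0$, put $\cH_s=\bigcap_E\cH_s(E)$, where $E$ runs over all totally isotropic subspaces of $V_p$.
\end{Def}

This closed subspace is $G(\A)$-invariant. A function $f$ lies in $\cH_s(E)$ if and only if $\pi(\varphi)f=0$ for all $\varphi\in C_c^\infty(\mathcal N(E))$ whose Fourier transform is supported on forms of rank greater than $2s$. When $f$ has a level, these identities hold pointwise. Consequently,
\begin{equation}\label{restrict}
\text{if $f\in\cH_s$ has level $m$, then so does $f|_{[G_{n-j}]}$, and $f|_{[G_{n-j}]}\in\cH_s$.}
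\end{equation}

\begin{Lem}\label{pure}
\begin{enumerate}
\item Let $Z$ be a Borel set of alternating forms on $E$. If $\{g\in\GL(E):g\beta\in Z\}$ has Haar measure zero for every $\beta$, then $P_E(Z)=0$.
\item Let $k$ be the Witt index of $V_p$. If $1\leq s\leq k/6$, then $\cH_{s-1}=\cH_{s-1}(E)$ for every $E$ of dimension at least $2s$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) For each $f\in\cH$, Fubini's theorem gives $P_E(g^{-1}Z)f=0$ for almost all $g$. Since $\cH$ is separable, $P_E(g^{-1}Z)=0$ for some $g$. This projection is conjugate to $P_E(Z)$, because $g$ extends to an isometry of $V_p$.

(2) Let $E'\subset E$ have dimension at least $2s$. If $\beta$ has rank at least $2s$, then so does $(g\beta)|_{E'}$ for $g$ outside a proper algebraic subset of $\GL(E)$. By (1), $\cH_{s-1}(E)=\cH_{s-1}(E')$. Now let $E_1,E_2$ be totally isotropic of dimension $2s$. A maximal totally isotropic subspace meets $(E_1+E_2)^\perp$ in a subspace $E_3$ of dimension at least $k-4s\geq2s$. Passing through $E_1+E_3$, $E_3$ and $E_3+E_2$, we find $\cH_{s-1}(E_1)=\cH_{s-1}(E_2)$. Finally, $\cH_{s-1}(E)=\cH$ if $\dim E<2s$.
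\end{proof}

\subsection{Hecke operators}

For a right $K_p$-invariant function $f$, put
\[
(T_\lambda f)(x)=\int_{K_p}f(x\kappa t_\lambda)\,d\kappa ,
\]
where $K_p$ has volume $1$. The next estimate is an application of Herz's majorization principle \cite{He}.

\begin{Prop}\label{decay}
Let $n\geq100$, $l=\lfloor k/3\rfloor$ and $1\leq s\leq l/4$. The norm of $T_\lambda$ on the $K_p$-invariant functions in $\cH_{s-1}^\perp$ is at most $p^{-s|\lambda|/100}$.
\end{Prop}

\begin{proof}
We may assume $\lambda\neq0$. Note that $l\geq16$. Let $E$, $E_1$ and $E_2$ be spanned by $f_1,\dots,f_k$, by $f_1,\dots,f_{2l}$ and by $f_{2l+1},\dots,f_{2l+s}$ respectively. By Lemma \ref{pure}(2), the restriction of $P_E$ to $\cH_{s-1}^\perp$ is carried by forms of rank at least $2s$. By Lemma \ref{pure}(1), it is even carried by the forms $\beta$ for which $\beta(E_2,-)\subset E_1^*$ has dimension $s$. We push it forward to a projection-valued measure $P$ on the Grassmannian of $s$-dimensional subspaces of $E_1^*$. Then $P$ is equivariant for $\GL_{2l}(\Z_p)\subset K_p$ and for the diagonal torus.

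Let $f,f'\in\cH_{s-1}^\perp$ be $K_p$-invariant unit vectors. The measures $\|P(\cdot)f\|^2$ and $\|P(\cdot)f'\|^2$ both equal the $\GL_{2l}(\Z_p)$-invariant probability measure $\mu$. Let $t\in K_pt_\lambda K_p$ be diagonal, and let $t_1$ be its action on $E_1^*$. The Jacobian of $t_1$ with respect to $\mu$, at the column span of a $2l\times s$ matrix $X$, is the locally constant function
\[
J=|\det t_1|_p^{\,s}\left(\frac{\|\wedge^sX\|}{\|\wedge^s(t_1X)\|}\right)^{2l},
\]
where $\|\wedge^sX\|$ is the largest absolute value of a maximal minor. The Cauchy-Schwarz inequality on the cells of a fine partition gives
\[
|\langle T_\lambda f,f'\rangle|=|\langle\pi(t)f,f'\rangle|\leq\int J^{1/2}d\mu .
\]
We realize $\mu$ by taking $X$ Haar-random with entries in $\Z_p$. Let $X_1$ and $X_2$ be the upper and lower $l\times s$ blocks of $X$.

Put $S=\lambda_1+\dots+\lambda_l$ and $S'=\lambda_{l+1}+\dots+\lambda_{2l}$, so that $S\geq|\lambda|/4$ and $S'\leq l\lambda_l$. Since $K_p$ contains the exchange of $f_i$ and $f_i'$, we may choose the signs of the exponents of $t$ freely. There are two cases.
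\begin{itemize}
\item[a)] If $S'\leq S/2$, let the $i$-th entry of $t_1$ have absolute value $p^{-\lambda_i}$ for $i\leq l$ and $p^{\lambda_i}$ for $i>l$. Then $J\leq p^{s(S'-S)}\|\wedge^sX_2\|^{-2l}$.
\item[b)] If $S'>S/2$, take the opposite signs. Then $J\leq p^{s(S-S')-2ls\lambda_l}\|\wedge^sX_1\|^{-2l}$.
\end{itemize}
In both cases $J\leq p^{-sS/2}\|\wedge^sY\|^{-2l}$, with $Y$ a Haar-random $l\times s$ matrix over $\Z_p$. Integrating one column at a time, we find
\[
\int\|\wedge^sY\|^{-l/2}dY=\prod_{i=0}^{s-1}\frac{1-p^{-(l-i)}}{1-p^{-(l/2-i)}}\leq\prod_{e\geq4}(1-3^{-e})^{-1}\leq p^{1/16}.
\]
Hence $\int J^{1/4}d\mu\leq p^{-sS/16}$. Since $\int J\,d\mu=1$, H\"older's inequality gives
\[
\int J^{1/2}d\mu\leq\Big(\int J^{1/4}d\mu\Big)^{2/3}\leq p^{-sS/24}\leq p^{-s|\lambda|/96}.\qedhere
\]
\end{proof}

\subsection{A mean value inequality}

For $E$ totally isotropic, let $\mathcal N_0(E)\subset K_p$ be the subgroup of $\mathcal N(E)$ corresponding to $\wedge^2(E\cap\Lambda_p)$.

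\begin{Lem}\label{generation}
For $n\geq16$, the group $K_p$ is a product $S_1S_2\cdots S_c$ of subsets, with $c$ bounded by an absolute constant $C_1$, such that each $S_i$ either is a group $\mathcal N_0(E)$ or has at most $p^{nj}$ elements modulo $p^j$ for every $j\geq1$.
\end{Lem}

This lemma is proved in the Appendix. Bounded generation by block subgroups, uniformly in the rank, is used in a related way in \cite{Ka}.

\begin{Prop}\label{mean}
Let $n\geq16$ and $s,j\geq1$. If $f\in\cH_s$ has level $Mp^j$, then for all $x\in[G]$,
\[
|f(x)|^2\leq p^{C_1snj}\int_{K_p}|f(x\kappa)|^2d\kappa .
\]
\end{Prop}

\begin{proof}
Let $\mathcal W$ be the $K_p$-stable space of functions of level $Mp^j$ in $\cH_s$. A character of $\mathcal N_0(E)$ occurring in $\mathcal W$ is the restriction of a form $\beta$ of rank at most $2s$ with $p^j\beta$ integral on $E\cap\Lambda_p$. Thus $p^j\beta=\sum_{i=1}^sa_i\wedge b_i$ with integral linear forms $a_i,b_i$, and the character depends only on these forms modulo $p^j$. So there are at most $p^{snj}$ such characters.

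It follows that for each set $S_i$ of Lemma \ref{generation}, the operators $\pi(S_i)$ on $\mathcal W$ span a space of dimension at most $p^{snj}$. Hence $\pi(K_p)$ spans a space of dimension at most $p^{C_1snj}$. The matrix coefficients of $\mathcal W$ form a translation-invariant space of functions on $K_p$ of the same dimension, and $\kappa\mapsto f(x\kappa)$ is one of them. On a translation-invariant space of dimension $d$, the reproducing kernel equals $d$ on the diagonal, so $\|\varphi\|_\infty^2\leq d\|\varphi\|_2^2$.
\end{proof}

\section{Orthogonal frames}

In this section we show that every point of $[G_n]$ is close to $[G_{n-r}]$, and that a translate of $[G_{n-r}]$ is well spread in $[G_n]$. Here
\[
r=\lfloor\varepsilon n\rfloor,\qquad n\geq n_1=\max(100,2/\varepsilon),\qquad q=p^{2a},
\]
where $a\geq1$ is an integer and $\varepsilon\leq1/20$ is the absolute constant fixed after the next lemma.

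\subsection{Construction of frames}

\begin{Lem}\label{four}
There is a constant $C_0$ with the following property. If an integral lattice contains $13$ linearly independent vectors of length at most $B$, with $B\geq2$, then it contains four mutually orthogonal vectors on which $Q$ takes a common value $c$ with $1\leq c\leq B^{C_0}$.
\end{Lem}

\begin{proof}
Orthogonalizing and clearing denominators, we get nonzero orthogonal vectors $y_0,\dots,y_{12}$ of length $B^{O(1)}$. Divide $y_1,\dots,y_{12}$ into three groups of four. By iv), the $i$-th group has an integral combination $y_i'$ with $Q(y_i')=z_i^2Q(y_0)$ and $1\leq z_i\leq B^{O(1)}$. With $z=z_1z_2z_3$, take $zy_0$ and the three vectors $(z/z_i)y_i'$.
\end{proof}

We fix $\varepsilon=1/(20C_0+20)$.

\begin{Lem}\label{exist}
If $p^a\geq(n^3M)^{4C_0+4}$, then every lattice $L$ in the genus of $\Lambda_n$ contains $r$ mutually orthogonal vectors $x_i$ with $Q(x_i)=4q$.
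\end{Lem}

\begin{proof}
Suppose that $x_1,\dots,x_j$ have been found, with $j<r$. Their orthogonal complement $P$ in $L$ has covolume at most $M^{3/2}(2p^a)^j$. Its successive minima are at least $1$, and by Minkowski's second theorem their product is at most $n^{n/2}\covol(P)$. At least $n/5$ of them have index $\geq\lceil3n/4\rceil$. Hence $P$ contains $\lceil3n/4\rceil$ independent vectors of length at most
\[
B=n^3M(2p^a)^{5\varepsilon}.
\]
Let $P_1$ be the intersection of $L$ with their span. Choose $y_1,\dots,y_4\in P_1$ as in Lemma \ref{four}, and let $P_2$ be their orthogonal complement in $P_1$.

The lattice $P_2$ is primitive in $L$ of corank at most $n/4+4$. For every $v$, the bilinear form on $L/vL$ has rank at least $n-3$, so the form on $P_2/vP_2$ has rank at least $n/2-11\geq5$. By i), every completion of $P_2$ contains a hyperbolic plane and so represents $4q$. Therefore some $y\in P_2$ satisfies $Q(y)\equiv4q\bmod c$.

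The map $x\mapsto cx-\sum\langle x,y_i\rangle y_i$ shows that $P_2\otimes\Q$ is spanned by vectors of $P_2$ of length at most $cB$. After changing $y$ modulo $cP_2$, we may therefore assume
\[
|y|\leq nc^2B\leq B^{2C_0+2}=(n^3M)^{2C_0+2}(2p^a)^{1/2}\leq2p^a .
\]
By Lagrange's theorem, $4q-Q(y)=c(m_1^2+\dots+m_4^2)$ with $m_i\in\Z$. We take $x_{j+1}=y+\sum m_iy_i$.
\end{proof}

\begin{Prop}\label{close}
Assume $p^a\geq(n^3M)^{4C_0+4}$. Every point of $[G_n]$ is represented by a product $hu$, where $h\in G_{n-r}(\A)$ and $\pi(u)$ maps functions of level $Mp^j$ to functions of level $256Mp^{j+4a}$, for all $j\geq0$.
\end{Prop}

\begin{proof}
Let $g$ represent the point, and put $L=g\Lambda_n$. By Lemma \ref{exist} and Witt's theorem, we may choose $g$ so that $2p^ae_1,\dots,2p^ae_r\in L$. Let $P=L\cap V_{n-r}$.

For $v\nmid2p$ we have $L_v=\Z_v^r\perp P_v$. By cancellation, $L_v=h_v\Lambda_{n,v}$ for some $h_v\in G_{n-r}(\Q_v)$, and we take $h_v=1$ when $L_v=\Lambda_{n,v}$.

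For $v\in\{2,p\}$, orthogonal projection shows that
\[
4qL_v\subset2p^a\Z_v^r\perp P_v\subset L_v .
\]
Since $2L_v^\#\subset L_v$ and $P_v^\#$ is the projection of $L_v^\#$, we also have $8qP_v^\#\subset P_v$. Lemma \ref{comm} gives $h_v$ with $16q\,h_v\Lambda_{n-r,v}\subset P_v$ and $4P_v\subset h_v\Lambda_{n-r,v}$. Hence $16q\,h_v\Lambda_{n,v}\subset L_v$ and $16qL_v\subset h_v\Lambda_{n,v}$.

Put $u=h^{-1}g$. Then $16q\,u^{\pm1}\Lambda_v\subset\Lambda_v$ for all $v$. Thus $u^{-1}K(256q^2m)u\subset K(m)$ for all $m$.
\end{proof}

\subsection{Counting frames}

Choose $w_1,\dots,w_r\in\Lambda_{n-r,p}$ with $\langle w_i,w_{i'}\rangle=-\delta_{ii'}$, which is possible because $\Lambda_{n-r,p}$ contains $r$ orthogonal hyperbolic planes. For $0\leq j\leq r$, let $u_j\in G_n(\Q_p)$ multiply $e_i+w_i$ by $p^{-a}$ and $e_i-w_i$ by $p^a$ for $i\leq j$, and fix the orthogonal complement of these vectors. The goal of this subsection is the following inequality.

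\begin{Prop}\label{spread}
Assume $p^a\geq(3nM^2)^{128}$. For every function $F\geq0$ of level $M$ on $[G_n]$ and every integer $\tau\geq1$,
\[
\int_{[G_{n-r}]}F(hu_r)\,dh\leq p^{an+a\tau r/128}\,\|F\|_1+p^{-a\tau n/32}\,\|F\|_\infty .
\]
\end{Prop}

Let $\Omega_j$ be the set of tuples $(x_1,\dots,x_j)$ in $\prod_v\Lambda_v$ such that
\begin{itemize}
\item[a)] $\langle x_i,x_{i'}\rangle=q\delta_{ii'}$;
\item[b)] $x_i\equiv p^ae_i\bmod M$;
\item[c)] the $x_i$ are linearly independent modulo $p$.
\end{itemize}
For $g\in G(\A)$, a \emph{$j$-frame of $g$} is a tuple $X\in V^j$ with $g^{-1}X\in\Omega_j$. Put $X_j^0=(p^ae_1,\dots,p^ae_j)$. Since $u_j^{-1}(p^ae_i)=\frac12(q(e_i+w_i)+(e_i-w_i))$ at $p$, the tuple $X^0_j$ is a $j$-frame of $u_j$. Let $\nu_j$ be the mean over $[G]$ of the number of $j$-frames, so that $\nu_0=1$.

\begin{Lem}\label{unfold}
Let $\Phi(g,X)\geq0$ satisfy $\Phi(\gamma g\kappa,\gamma X)=\Phi(g,X)$ for $\gamma\in G(\Q)$ and $\kappa\in K(M)$. Then
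\[
\int_{[G_n]}\ \sum_{X\text{ a $j$-frame of }g}\Phi(g,X)\,dg=\nu_j\int_{[G_{n-j}]}\Phi(hu_j,X_j^0)\,dh .
\]
\end{Lem}

\begin{proof}
We first check that $K(M)$ is transitive on $\Omega_j$. At $v\nmid M$, including $v=p$, this is ii). Let $v\mid M$, and let $e\equiv e'\bmod M\Lambda_v$ with $Q(e)=Q(e')=1$. The vector $w=(e+e')/2$ is congruent to $e$ modulo $M/2$, and $Q(w)=1-Q(e-e')/4\equiv1\bmod M$. So the reflections in $e$ and in $w$ preserve $\Lambda_v$ and are congruent modulo $M$. The first followed by the second lies in $K(M)$, sends $e$ to $e'$, and fixes the vectors orthogonal to both. We apply this to one vector of the tuple at a time.

By Witt's theorem, every $j$-frame is a $G(\Q)$-translate of $X_j^0$. By transitivity, $X_j^0$ is a $j$-frame of $g$ exactly when $g\in G_{n-j}(\A)u_jK(M)$. The left side therefore unfolds to the integral of $\Phi(g,X_j^0)$ over $G_{n-j}(\Q)\backslash G_{n-j}(\A)u_jK(M)$. By invariance of Haar measure, this is a constant multiple of the integral on the right. Taking $\Phi=1$ identifies the constant.
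\end{proof}

For a $j$-frame $X$ of $g$, let $P_X$ be the orthogonal complement of $X$ in $g\Lambda$. By the proof just given, its covolume $\Delta_j$ depends only on $j$. We define the \emph{defect} of $X$ to be
\[
\delta(X)=\#\{\xi\in(MP_X)^\#:|\xi|\leq np^{-a}\}.
\]
For an $r$-frame $X$, let $\delta^*(X)$ be the largest defect of its initial segments of length $0,\dots,r-1$.

\begin{Lem}\label{count}
For every $g$ and every $T\geq1$, the number of $r$-frames of $g$ with $\delta^*(X)\leq T$ is at most $(8qT)^r\nu_r$.
\end{Lem}

\begin{proof}
For $j<r$, put $d=n-j$ and $B_j=(2\pi eq/d)^{d/2}/(M^d\Delta_j)$.

The vectors that extend a $j$-frame $X$ to a $(j+1)$-frame have $Q(x)=q$ and lie in one coset $x_0+MP_X$. Put $\sigma^2=2\pi q/d$. By Poisson summation and v), their number is at most
\[
e^{d/2}\sum_{x\in x_0+MP_X}e^{-\pi Q(x)/\sigma^2}\leq B_j\sum_{\xi\in(MP_X)^\#}e^{-\pi\sigma^2Q(\xi)}\leq2B_j\,\delta(X).
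\]
So the number to be bounded is at most $(2T)^r\prod_{j<r}B_j$, and it suffices to prove $\nu_{j+1}/\nu_j\geq B_j/(4q)$.

By Lemma \ref{unfold}, $\nu_{j+1}/\nu_j$ is the mean in vi) for $P=u_j\Lambda_n\cap V_{n-j}$, with $U$ given by conditions b) and c). We bound the local densities from below.

For $v\nmid Mp$, the lattice $P_v$ is unimodular and $q$ is a unit, so $\alpha_v\geq1-v^{-2}$. The product of these factors exceeds $1/2$.

For $v\mid M$, write $x\in U_v$ as $(p^a+Mz)e_{j+1}+My$ with $y\perp e_{j+1}$. Then
\[
Q(x)-q=2M\Big(p^az+\frac M2\big(z^2+Q(y)\big)\Big).
\]
For fixed $y$, the expression in large parentheses is a measure-preserving bijection of $\Z_v$ as a function of $z$. Hence $\alpha_v\geq|M|_v^d$.

At $p$, the lattice $P_p$ splits off a hyperbolic plane $\Z_pf+\Z_pf'$. If $x\in P_p$ and $\langle x,f\rangle$ is a unit, then $x\in U_p$, because $f$ is orthogonal to $X_j^0$. On this set of vectors, $Q(x)$ is uniformly distributed in $\Z_p$. Hence $\alpha_p\geq1-1/p\geq1/2$.

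Finally, Stirling's formula gives $\Gamma(d/2)\leq(d/2e)^{d/2}$, since $d\geq14$. Thus vi) yields $\nu_{j+1}/\nu_j\geq B_j/(4q)$.
\end{proof}

\begin{Lem}\label{tail}
Put $\varrho=nM^2$, and assume $p^a\geq(3\varrho)^{128}$. Regard $X_r^0$ as a frame of $hu_r$. For $\tau\geq1$, the set of $h\in[G_{n-r}]$ with $\delta^*(X_r^0)>(3\varrho)^\tau$ has measure at most $p^{-a\tau n/32}$.
\end{Lem}

\begin{proof}
Put $L=hu_r\Lambda_n$ and $R=h\Lambda_{n-r}$. Let $W$ be the direct summand of $R_p$ spanned by the vectors $h_pw_i$. By the definition of $u_r$, each vector of $p^aL$ is a pair $(z,y)\in\Z^r\perp R$ with
\[
y\equiv\sum_iz_i\,h_pw_i\bmod p^aR_p .
\]
Let $X=X_j^0$ with $j<r$. The lattice $(MP_X)^\#$ is the projection of $M^{-1}L^\#\subset M^{-2}L$. A vector counted by $\delta(X)$ therefore has the form $M^{-2}p^{-a}(z_{j+1},\dots,z_r,y)$, with $(z,y)$ as above, $|y|\leq\varrho$, and $|z_i|\leq\varrho$ for $i>j$. It is determined by $y$, because $z_i\equiv-\langle y,h_pw_i\rangle\bmod p^a$ and $2\varrho<p^a$. Thus
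\[
\delta^*(X_r^0)\leq\#\mathcal Y,\qquad\mathcal Y=\{y\in R:|y|\leq\varrho,\ y\in W+p^aR_p\}.
\]
An integral lattice of rank $d$ has at most $(3\varrho)^d$ vectors of length at most $\varrho$. Hence $\mathcal Y$ contains $\tau$ linearly independent vectors whenever $\delta^*(X^0_r)>(3\varrho)^\tau$.

Multiplying $h$ on the right by a random element of $\Or(\Lambda_{n-r,p})$ leaves $R$ unchanged and replaces $W$ by $\kappa W$, with $\kappa$ Haar-random in $\Or(R_p)$. Fix independent $y_1,\dots,y_\tau\in R$ of length at most $\varrho$. There are at most $(3\varrho)^{n\tau}\leq p^{a\tau n/128}$ such tuples. It thus suffices to show that the $y_i$ all lie in $\kappa W+p^aR_p$ with probability at most $p^{-a\tau n/16}$.

The lattice spanned by the $y_i$ has index at most $\varrho^\tau$ in its saturation. So at least $\tau'=\lceil\tau/2\rceil$ of its elementary divisors in $R$ are at most $\varrho^2\leq p^{a/2}$. Let $y_1',\dots,y'_{\tau'}$ be the corresponding members of an adapted basis of $R$, and put $b=\lceil a/2\rceil$. Our event implies that every $\kappa^{-1}y_i'$ lies in $W+p^bR_p$. This is impossible unless $\tau'\leq r$, and it leaves at most $p^{br\tau'}$ possibilities for the tuple $(\kappa^{-1}y_i')$ modulo $p^b$.

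This tuple is uniformly distributed on its orbit, whose size we now bound from below. Take a maximal totally isotropic summand of $R_p$, intersect it with the orthogonal complement of the $y_i'$, and pass to a summand $E$ that is independent of the $y_i'$ modulo $p$. We can do this with
\[
\operatorname{rank}E\geq(n-r)/2-1-2\tau'\geq n/4+r .
\]
By ii), all tuples $(y_i'+x_i)$ with $x_i\in E$ lie in the orbit. The probability is therefore at most $p^{-b\tau'n/4}\leq p^{-a\tau n/16}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{spread}]
Let $T=(3\varrho)^\tau\leq p^{a\tau/128}$. By Lemma \ref{tail}, the points $h$ with $\delta^*(X_r^0)>T$ contribute at most the second term. For the others, apply Lemma \ref{unfold} to $F(g)$ times the indicator function of $\delta^*(X)\leq T$. By Lemma \ref{count} they contribute at most $(8qT)^r\|F\|_1$, and $(8q)^r\leq p^{an}$.
\end{proof}

\section{The sup-norm bound and final formulas}

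Fix an absolute constant $\eta\geq3$ with $256(1-\varepsilon/2)^\eta\leq1$. Then fix an absolute constant $A\geq1$ such that the condition
\begin{equation}\label{large}
p^a\geq(n^\eta M)^A
\end{equation}
implies the hypothesis of Proposition \ref{close}, and also that of Proposition \ref{spread} with $256M$ in place of $M$.

\begin{Thm}\label{sup}
There are constants $C_2,C_3$ such that the following holds. Let $n\geq3$, $s\geq1$ and $j\geq0$, and assume \eqref{large}. Then every $f\in\cH_s$ of level $Mp^j$ on $[G_n]$ satisfies
\[
\|f\|_\infty^2\leq p^{sn(C_2j+C_3a)}\,\|f\|_2^2 .
\]
\end{Thm}

\begin{proof}
Take $C_2\geq\max(n_1,8C_1/\varepsilon)$ and $C_3\geq\max(4n_1,4(4C_2+12C_1+3)/\varepsilon)$. We argue by induction on $n$, for all $M$ and $j$ at once. For $n<n_1$, the claim follows from Lemma \ref{trivial}.

Let $n\geq n_1$. Then $n-r\leq(1-\varepsilon/2)n$, so \eqref{large} also holds for $n-r$ and $256M$. Assume $\|f\|_2=1$, and write a point where $|f|$ is maximal as $h_0u$, following Proposition \ref{close}. The function $f_1=\pi(u)f$ lies in $\cH_s$ and has level $256Mp^{j+4a}$. By \eqref{restrict} and the induction hypothesis,
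\[
\|f\|_\infty^2=|f_1(h_0)|^2\leq p^{s(n-r)(C_2(j+4a)+C_3a)}\int_{[G_{n-r}]}|f_1(h)|^2dh .
\]
The function $f_2=\pi(u_r^{-1})f_1$ lies in $\cH_s$, has level $256Mp^{j+6a}$, and satisfies $f_1(h)=f_2(hu_r)$. Put $F(x)=\int_{K_p}|f_2(x\kappa)|^2d\kappa$. Then $F$ has level $256M$, with $\|F\|_1=1$ and $\|F\|_\infty\leq\|f\|_\infty^2$. Propositions \ref{mean} and \ref{spread} give
\[
\|f\|_\infty^2\leq Z\left(p^{an+a\tau r/128}+p^{-a\tau n/32}\|f\|_\infty^2\right)
\]
for every $\tau\geq1$, where
\[
\log_pZ=s(n-r)\big(C_2(j+4a)+C_3a\big)+C_1sn(j+6a).
\]
Choose the least $\tau$ with $p^{a\tau n/32}\geq2Z$. The second term can then be absorbed on the left. Moreover
\[
p^{a\tau r/128}\leq\big(p^{a\tau n/32}\big)^{\varepsilon/4}\leq(2Zp^{an})^{\varepsilon/4}.
\]
Hence $\|f\|_\infty^2\leq Z^{1+\varepsilon/4}p^{3an}$. Since $(1+\varepsilon/4)(1-\varepsilon/2)\leq1-\varepsilon/4$, we obtain
\[
\frac{\log_p\|f\|_\infty^2}{sn}\leq\Big(1-\frac\varepsilon4\Big)(C_2j+C_3a)+2C_1j+(4C_2+12C_1+3)a\leq C_2j+C_3a .\qedhere
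\]
\end{proof}

We next identify $\cH_0$. Let $G'$ be the image of $\mathrm{Spin}(V)(\A)$ in $G(\A)$; it is a normal subgroup. The groups $\mathcal N(E)$ generate a noncentral normal subgroup of the image of $\mathrm{Spin}(V)(\Q_p)$. That image is perfect and simple modulo its center, so they generate all of it. By strong approximation, $\mathrm{Spin}(V)(\Q)\,\mathrm{Spin}(V)(\Q_p)$ is dense in $\mathrm{Spin}(V)(\A)$. Therefore a function of level $M$ lies in $\cH_0$ if and only if it is $G'$-invariant.

\begin{Thm}\label{adelic}
There is a constant $C_4$ such that the following holds for $n\geq100$. Let $T$ be a product of operators $T_\lambda$, and let $D$ be the product of their indices $p^{|\lambda|}$. Let $\varphi$ be a function of level $M$ on $[G_n]$, and let $\varphi_0$ be its projection to $\cH_0$. If $D\geq(nMp)^{C_4n}$, then
\[
\|T\varphi-T\varphi_0\|_\infty\leq D^{-1/200}\|\varphi\|_1 .
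\]
\end{Thm}

\begin{proof}
Let $s_0=\lfloor l/4\rfloor$, with $l$ as in Proposition \ref{decay}, so that $s_0\geq n/32$. The space $\mathcal V$ of functions of level $M$ is the orthogonal sum of the $T$-stable subspaces
\[
\mathcal V_0=\mathcal V\cap\cH_0,\qquad\mathcal V_s=\mathcal V\cap\cH_s\cap\cH_{s-1}^\perp\quad(1\leq s<s_0),\qquad\mathcal V_{s_0}=\mathcal V\cap\cH_{s_0-1}^\perp .
\]
For $1\leq s\leq s_0$ and $f\in\mathcal V_s$ we have $\|f\|_\infty^2\leq B^s\|f\|_2^2$, where $B=(nMp)^{C_5n}$. For $s<s_0$ this is Theorem \ref{sup}, with $j=0$ and the least $a$ satisfying \eqref{large}. For $s=s_0$ it is Lemma \ref{trivial}.

Let $\varphi_s$ be the component of $\varphi$ in $\mathcal V_s$. From $\|\varphi_s\|_2^2=\langle\varphi,\varphi_s\rangle\leq\|\varphi\|_1\|\varphi_s\|_\infty$ we get $\|\varphi_s\|_2\leq B^{s/2}\|\varphi\|_1$. Proposition \ref{decay} now gives
\[
\|T\varphi_s\|_\infty\leq B^{s/2}\|T\varphi_s\|_2\leq(BD^{-1/100})^s\|\varphi\|_1 .
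\]
With $C_4=400C_5$ we have $BD^{-1/100}\leq D^{-3/400}$, and the theorem follows by summing over $s\geq1$.
\end{proof}

We can now return to an arbitrary lattice.

\begin{Thm}\label{main}
There is an absolute constant $C$ with the following property. Let $L$ be a positive definite integral lattice of rank $n\geq100$ and level $N$, and let $p\nmid2N$ be a prime. Starting from $L$, pass successively to uniformly random neighbors of types $\lambda^{(1)},\dots,\lambda^{(m)}$. Let $L''$ be the resulting lattice and $\mathcal S$ its spinor genus, which does not depend on the random choices. Put $D=p^{|\lambda^{(1)}|+\dots+|\lambda^{(m)}|}$. If $D\geq(nNp)^{Cn}$, then for every $L'\in\mathcal S$,
\[
\mathrm{Prob}(L''\cong L')=\frac{1+\theta}{|\Or(L')|\cdot\mass(\mathcal S)},\qquad|\theta|\leq D^{-1/200}.
\]
\end{Thm}

\begin{proof}
Choose $\Lambda_3$, $M=8N^2$ and $g_0$ by Lemma \ref{standard}. The map $x\mapsto xg_0^{-1}L$ from $[G]$ to the set of classes in the genus of $L$ is right $K(M)$-invariant. It carries the invariant measure to the probability measure $\mu$ proportional to $1/|\Or(L')|$.

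Let $\varphi$ be the indicator function of the class of $L'$, divided by $\mu(L')$. Then $\|\varphi\|_1=1$. For $T=T_{\lambda^{(1)}}\cdots T_{\lambda^{(m)}}$ we have $(T\varphi)(g_0)=\mathrm{Prob}(L''\cong L')/\mu(L')$. The $G'$-invariant functions on the genus are those that are constant on spinor genera. Thus $\varphi_0$ is the indicator function of $\mathcal S$ divided by $\mu(\mathcal S)$, and $(T\varphi_0)(g_0)=1/\mu(\mathcal S)\geq1$. Apply Theorem \ref{adelic}.
\end{proof}

\begin{Thm}\label{denominator}
There is an absolute constant $C'$ with the following property. Let $L$ be a positive definite integral lattice of rank $n\geq100$ and level $N$.
\begin{enumerate}
\item For every $L'$ in the genus of $L$, there are an isometry $\sigma:L'\otimes\Q\to L\otimes\Q$ and a positive integer $d\leq(nN)^{C'}$, prime to $2N$, such that $d\,\sigma(L')\subset L$.
\item Let $P$ be a positive definite lattice of any rank such that $P_v$ embeds isometrically in $L_v$ for all $v$. Then $dP$ embeds isometrically in $L$ for some positive integer $d\leq(nN)^{C'}$ prime to $2N$.
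\end{enumerate}
\end{Thm}

\begin{proof}
(1) We first reach the spinor genus of $L'$. Write $L'\cong gL$ with $g$ a proper ad\`elic isometry, and write its spinor norm as a positive rational number times $w\in\prod_v\Z_v^\times$. Positive rational numbers are spinor norms of global rotations, and units at $v\nmid2N$ are spinor norms of rotations of $L_v$ (\cite{O}, 101:8 and 92:5). So the spinor genus of $gL$ is determined by the square classes of the $w_v$ with $v\mid2N$.

Choose $m\equiv w\bmod8N$ with $1\leq m\leq8N$. For each prime power $v^e$ exactly dividing $m$, pass to a neighbor of type $(e,0,\dots,0)$ at $v$. Up to squares, the spinor norm of the total move is $m$ times a unit id\`ele with component $1/m$ at each $v\mid2N$. The resulting lattice $L_1$ therefore lies in the spinor genus of $L'$, and $mL_1\subset L$.

Let $p$ be a prime factor of $2N+1$, and let $b$ be the least even integer with $p^b\geq(nNp)^{3C}$. The type $(b,\dots,b)$ has index at least $(nNp)^{Cn}$. By Theorem \ref{main}, some neighbor of $L_1$ of this type is isometric to $L'$. We take $d=mp^b$.

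(2) The lattice $P$ embeds in some lattice of the genus of $L$ (\cite{O}, 102:5), and (1) applies to that lattice.
\end{proof}

\begin{Rmk}
Take $\lambda=(b,\dots,b)$ as in the last proof. A random neighbor $L''$ of $L$ is distributed essentially according to mass in the spinor genus of $L$, and $p^bL\subset L''\subset p^{-b}L$. A vector of $L''$ that is shortest up to a factor $\gamma$ thus gives a vector of $L$ that is shortest up to the factor $\gamma p^{2b}=\gamma(nN)^{O(1)}$. In this sense the approximate shortest vector problem for the worst lattice of a spinor genus reduces to the problem for a random one, with polynomial loss. For ideal lattices, a reduction of this kind is given in \cite{BDPW}.
\end{Rmk}

\section{The genus of $x_1^2+\cdots+x_n^2$}

The genus of $\Z^n$ consists of the odd unimodular lattices of rank $n$, and here $N=1$. Reflections in vectors with $Q=1,3,5,7$ show that every $2$-adic unit is a spinor norm of $\Z_2^n$ when $n\geq4$, so there is only one spinor genus. The mass formula (\cite{CS1}; see also Section 6 of \cite{Cho}) and Stirling's formula give
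\begin{equation}\label{massZn}
\log\mass(\operatorname{gen}\Z^n)=\tfrac14n^2\log n+O(n^2).
\end{equation}

\begin{Thm}
There is an absolute constant $C''$ such that the following holds. Let $n\geq100$, let $p$ be an odd prime, and let $b$ be an even integer with $p^b\geq(np)^{C''}$.
\begin{enumerate}
\item Every odd unimodular lattice of rank $n$ is isometric to a lattice between $p^b\Z^n$ and $p^{-b}\Z^n$. In other words, it comes from a self-dual code of length $n$ over $\Z/p^{2b}\Z$.
\item If $f$ is a positive definite form in $n-3$ variables with integral Gram matrix, then $p^{2b}f$ is a sum of $n$ squares of integral linear forms.
\item The diameter of Kneser's $p$-neighbor graph on the genus of $\Z^n$ lies between
\[
\frac{n\log n-O(n)}{4\log p}\qquad\text{and}\qquad C''\,\frac{n\log(np)}{\log p}.
\]
\item Let $M$ be divisible by $4$ and prime to $p$, and assume $p^b\geq(nMp)^{C''}$. For every $\kappa\in\prod_{v\mid M}\mathrm{SO}_n(\Z_v)$ of trivial spinor norm, there is $\gamma\in\Or_n(\Q)$ such that $p^b\gamma$ is integral and $\gamma\equiv\kappa\bmod M$.
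\end{enumerate}
\end{Thm}

\begin{proof}
Part (1) is Theorem \ref{main} for the type $(b,\dots,b)$. Part (2) follows from (1), since every integral lattice of rank $n-3$ embeds in an odd unimodular lattice of rank $n$ \cite{CS2}.

The upper bound in (3) is Theorem \ref{main} for repeated steps of type $(1,0,\dots,0)$. For the lower bound, a lattice has fewer than $p^n$ Kneser neighbors, so at most $p^{nm}$ classes lie within $m$ steps of it. The class number exceeds the mass, and we use \eqref{massZn}.

For (4), take $\Lambda_3=\Z^3$ and $T=T_\lambda$ with $\lambda=(b,\dots,b)$. Let $\varphi$ be the indicator function of $G(\Q)\kappa K(M)$, scaled so that $\|\varphi\|_1=1$. Then $\varphi_0$ is the similarly scaled indicator function of $G(\Q)G'K(M)$. This set contains $K_pt_\lambda$, so $(T\varphi_0)(1)\geq1$. By Theorem \ref{adelic}, $(T\varphi)(1)>0$. Hence $\gamma K_pt_\lambda$ meets $\kappa K(M)$ for some $\gamma\in G(\Q)$, and this $\gamma$ has the required properties.
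\end{proof}

\begin{Rmk}
By the lower bound in (3), the conclusion of Theorem \ref{main} fails for $D\leq n^{cn}$ when $c<1/4$ and $n$ is large. Similarly, at most $d^{2n^2}$ lattices lie between $d\Z^n$ and $d^{-1}\Z^n$. By \eqref{massZn}, some class therefore requires a denominator $d\geq n^{1/8-o(1)}$ in Theorem \ref{denominator}. Thus both theorems have the correct dependence on $n$, apart from the constants in the exponents.
\end{Rmk}

\section{Appendix: The proof of Lemma \ref{generation}}

\begin{proof}
Write $\Lambda_p=(E\oplus E')\perp P$, where $E$ and $E'$ are totally isotropic summands in duality, of even rank $2m\geq6$, and $P$ has rank at most $4$. We also write $\mathcal N_0(E)$ for the group attached to $E\otimes\Q_p$. Let $\mathcal R$ consist of the identity and the reflections in vectors of $\Lambda_p$ on which $Q$ is a unit. It has at most $p^{nj}$ elements modulo $p^j$. We reduce an arbitrary $\kappa\in K_p$ in three steps.

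(1) The lattice $P$ has an orthogonal basis of vectors $e$ with $Q(e)$ a unit. Since $Q(e-\kappa e)+Q(e+\kappa e)=4Q(e)$, one of the two terms is a unit. So at most two reflections carry $\kappa e$ back to $e$, and they fix the basis vectors already treated. Using one more reflection to adjust the determinant, we get
\[
K_p=\mathcal R^9\cdot\mathrm{SO}(E\oplus E').
\]

(2) Let $\kappa\in\mathrm{SO}(E\oplus E')$, and work modulo $p$. The intersection $Z$ of $E'$ and $\kappa E'$ has even codimension in each of them. The space splits as $(Z\oplus Z')\perp(Y\oplus Y')$, where all four summands are totally isotropic, $E'=Z\oplus Y$ and $\kappa E'=Z\oplus Y'$. The sum of $Z'$ and the graph of a nondegenerate alternating map $Y\to Y'$ is a totally isotropic complement to both $E'$ and $\kappa E'$.

The group $\mathcal N_0(E')$ is transitive on the totally isotropic complements to $E'$, both over $\Z_p$ and modulo $p$. So there is $u\in\mathcal N_0(E')$ such that $u^{-1}\kappa E'$ is a complement to $E$. In the same way, $u^{-1}\kappa E'=u'E'$ for some $u'\in\mathcal N_0(E)$. The stabilizer of $E'$ is $\mathcal N_0(E')\GL(E)$. Hence
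\[
\mathrm{SO}(E\oplus E')=\mathcal N_0(E')\,\mathcal N_0(E)\,\mathcal N_0(E')\,\GL(E).
\]

(3) Split $E=E_1\oplus E_2$ into summands of rank $m$, and split $E'=E_1'\oplus E_2'$ dually. The groups $U^+$ and $U^-$ of block upper and block lower unitriangular matrices in $\GL(E)$ lie in $\mathcal N_0(E_1\oplus E_2')$ and $\mathcal N_0(E_2\oplus E_1')$ respectively. Given an element of $\GL(E)$, we can make its upper left block invertible modulo $p$ by multiplying on the left by an element of $U^+$. So it lies in $U^+U^-\diag(X,Y)U^+$ for some $X,Y\in\GL_m(\Z_p)$.

By Whitehead's identity, $\diag(Y^{-1},Y)\in(U^+U^-)^3$. It remains to treat the matrices $\diag(X,1)$. After removing a factor from the set $\{\diag(z,1,\dots,1):z\in\Z_p^\times\}$, which has fewer than $p^j$ elements modulo $p^j$, we may assume $\det X=1$. Over a commutative ring of stable rank one, every element of $\mathrm{SL}_m$ with $m\geq3$ is a product of two commutators of invertible matrices \cite{VW}. Finally,
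\[
\diag(XYX^{-1}Y^{-1},1)=\diag(X,X^{-1})\,\diag(Y,Y^{-1})\,\diag((YX)^{-1},YX)
\]
lies in $(U^+U^-)^9$. The list of factors obtained in this way does not depend on $\kappa$, and its length does not depend on $n$ or $p$.
\end{proof}

\end{document}
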